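\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[dvipsnames]{xcolor}
\usepackage{framed}
\definecolor{shadecolor}{HTML}{E0E0E0}
\usepackage{tcolorbox}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=RoyalBlue,citecolor=OliveGreen]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtcolorbox{algorithm}[1]{adjusted title={#1},fonttitle=\bfseries,beforeafter skip=12pt}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\KL}{D_{\mathrm{KL}}}
\DeclareMathOperator{\E}{\mathbf{E}}
\newcommand{\md}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\mf}{\mathsf{f}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}

\title{Optimal Collective Tree Exploration, with and without Randomness}
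\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In collective tree exploration, $k$ robots must visit every vertex of an unknown tree, each crossing at most one edge per round.
The best competitive ratio has been open since the problem was posed in 2004.
For deterministic algorithms, the published bounds are $\Omega(\log k/\log\log k)$ and $O(\log^2 k)$.
We show that the optimal ratio is $\Theta\big((\log k/\log\log k)^{3/2}\big)$, for randomized and deterministic algorithms alike.
The upper bound comes from a deterministic algorithm that maintains a fractional allocation greedily and rounds it down.
The matching lower bound holds against randomized algorithms.
It uses no adaptive adversary: a forest of critical Galton--Watson trees is already a worst case.
\end{abstract}

\section{Introduction}

One robot explores an unknown tree optimally, up to a constant factor, by depth-first search.
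A team faces a harder task.
It cannot tell which branches hide most of the work until it enters them, and a robot sent to the wrong branch needs time to come back.
Fraigniaud, G\k{a}sieniec, Kowalski, and Pelc~\cite{FGKP06} asked how much time a team of $k$ robots loses by not having a map.

They gave an $O(k/\log k)$-competitive algorithm, which remained the best for almost twenty years.
Cosson~\cite{Cos24} improved the ratio to $k/\exp(\Omega(\sqrt{\log k}))$.
Cosson and Massouli\'e reduced it to $O(\sqrt k)$~\cite{CM24} and, very recently, to $O(\log^2 k)$~\cite{CM26}.
The lower bound has stayed at $\Omega(\log k/\log\log k)$ since Dynia, {\L}opusza\'nski, and Schindelhauer~\cite{DLS07} proved it for deterministic algorithms in 2007; see also~\cite{DMNSS20}, and~\cite{CHMV26} for a recent account.
This paper determines the ratio up to a constant factor, and shows that randomization does not change it.

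\subsection{Collective Tree Exploration Problem}

The robots start at the root of a tree with $n$ vertices and depth $D$.
They move in synchronous rounds and share everything they learn.
The edges at a vertex become known when a robot first reaches it.
With a map, the team needs $\Theta(n/k+D)$ rounds, and this is the benchmark.

Two kinds of delay compete.
A subtree with too few robots progresses slowly, which is a \emph{latency} cost.
Robots sent to help are useless while they travel, which is a \emph{reconfiguration} cost.
The same choice arises at every distance scale of the tree, and the competitive ratio depends on how the losses at different scales combine.

\subsection{Algorithms and Barriers}

\begin{snugshade}
\noindent{\bfseries Algorithmic Results}
\begin{itemize}[topsep=4pt,itemsep=2pt]
\item A deterministic algorithm has competitive ratio $O\big((\log k/\log\log k)^{3/2}\big)$.
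\item With another choice of its parameter, it takes $O(n/k+D\log^{3/2}k)$ rounds.
\end{itemize}
\end{snugshade}

Our starting point is the work of Huang, Lou, and Xiao~\cite{HLX26} on Mixture-of-Experts serving, where GPUs are reassigned among experts to balance latency against reconfiguration.
The usual analysis of their regularized greedy algorithm loses a factor $\log k$.
They reduce it to $\sqrt{\log k}$ by observing that their dual objective responds sublinearly to rescaling.
They then round the fractional solution, using the fact that losing $O(1)$ GPUs per expert is harmless.

We carry this plan over, with robots as GPUs and unfinished subtrees as experts, although none of their lemmas applies directly.
A regularized allocation on a tree naturally loses two logarithms.
One is the sensitivity needed to follow the shallowest unfinished subtree.
The other is the number of times the team can be halved along a path.
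Our analysis values a fraction $x$ of the team sublinearly, at $x^{1-\Theta(\varepsilon)}$.
Every even split then yields a surplus of order $\varepsilon$, and we show that this pays for reconfiguration at rate $\sqrt\varepsilon$.
The second logarithm is thus replaced by its square root.
The price is that only a $k^{-O(\varepsilon)}$ fraction of the robots is guaranteed to do useful work, which we can afford for $\varepsilon\approx\log\log k/\log k$.

The algorithm must exploit synchrony, since asynchronous exploration has an $\Omega(\log^2 k)$ lower bound~\cite{CM25}.
Can random choices save more?
They cannot.

\begin{snugshade}
\noindent{\bfseries Hardness Results}
\begin{itemize}[topsep=4pt,itemsep=2pt]
\item Every randomized algorithm has competitive ratio $\Omega\big((\log k/\log\log k)^{3/2}\big)$.
\item The bound holds on $k$ independent critical Galton--Watson trees attached to a common root and truncated at depth $k$.
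\end{itemize}
\end{snugshade}

Cosson and Massouli\'e~\cite{CM25} conjectured that randomness is not an important resource in collective exploration.
Our two results confirm this for the competitive ratio in the synchronous model with complete communication.

The hardness proof compares three measures on vertex--time pairs: where the discoveries happen, where the robots are, and where unvisited vertices are waiting.
If exploration is fast, their totals agree up to a polylogarithmic factor.
The chain rule for relative entropy then gives one scale, out of $\Theta(\log k)$, at which the three measures are almost proportional and few robots travel.
At that scale, the number of waiting vertices in a typical subtree must be almost constant over time.
But this number is a random walk, whatever the algorithm does.

\subsection{Further Related Work}

\paragraph{Other Guarantees for Collective Exploration.}
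Bounds of the form $2n/k+f(k,D)$ were studied in~\cite{BCGX11,CMV23,Cos24,CM24}.
Ortolf and Schindelhauer~\cite{OS14} obtained a ratio that also depends on $n$ and $D$.
Dereniowski et al.~\cite{DDKPU15} showed that $O(D)$ rounds suffice when $k\ge Dn^{1+\Omega(1)}$.
For grids with rectangular obstacles, there is a randomized lower bound of $\Omega(\sqrt{\log k}/\log\log k)$~\cite{OS12}.

\paragraph{Regularization on Evolving Trees.}
Regularization is a standard way to control movement in online algorithms~\cite{BCN14}.
It was applied to growing trees for layered graph traversal~\cite{BCR22,BCC25} and for collective exploration~\cite{CM24}, and our recursively defined shares are a variant of those allocations.
From the tree-mining game~\cite{Cos24,CM24} we take the rule that a leaf with few robots stops advancing while they search below it depth-first.
Following one of several strategies through a slowly changing random pointer is also classical~\cite{BB00}.
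For Mixture-of-Experts serving itself, a constant ratio has since been obtained~\cite{DAm26}.

\paragraph{Multiscale Arguments and Transaction Costs.}
The asynchronous lower bound~\cite{CM25} rests on the construction of Bubeck, Coester, and Rabani~\cite{BCR23}, which also accumulates random-walk fluctuations over many scales.
Finding a well-behaved scale by averaging appears in prediction~\cite{Dru13} and in fractal geometry~\cite{HS12}.
Our exponent $3/2$ has the same origin as the rule that a small proportional transaction cost $\delta$ causes an investor to lose $\Theta(\delta^{2/3})$~\cite{JS04}.

\section{Preliminaries}

\paragraph{Notation.}
Write $[m]=\{1,\dots,m\}$ and $y_+=\max\{y,0\}$.
The tree $T$ has root $o$, $n\ge2$ vertices, and depth $D$.
The subtree of a vertex $v$ is $T_v$.
Its \emph{height} $h(v)$ is the largest distance from $v$ to a vertex of $T_v$.
For probability vectors $\alpha,\beta$, let $\KL(\alpha\|\beta)=\sum_i\alpha_i\ln(\alpha_i/\beta_i)$.
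Pinsker's inequality gives $|\alpha_i-\beta_i|\le\sqrt{\KL(\alpha\|\beta)/2}$ for every $i$.

\paragraph{Exploration Model.}
We use the complete communication model of~\cite{FGKP06}, in which computation is free.
All $k$ robots start at $o$.
In each \emph{round}, every robot stays or crosses one edge; robots may share vertices and edges.
A vertex is \emph{visited} once a robot has been there, and at that moment the team learns the edges to its children.
A vertex $v$ is \emph{finished} if all of $T_v$ is visited.
The team can always tell whether a known vertex is finished.

\paragraph{Competitive Ratios.}
Let $\ALG$ be the number of rounds until $o$ is finished, and let $\OPT$ be the least number possible when $T$ is known.
Cutting an Euler tour into $k$ pieces gives the upper bound in
\[
\max\Big\{\frac{n-1}{k},\,D\Big\}\ \le\ \OPT\ \le\ \Big\lceil\frac{2n}{k}\Big\rceil+D ~.
\]
An algorithm is \emph{$\Gamma$-competitive} if $\E[\ALG]\le\Gamma\cdot\OPT$ for every fixed tree, where the expectation is over the algorithm's random choices.
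Requiring a return to the root adds at most $D$ rounds and affects none of our results.
We assume throughout that $k$ exceeds a large constant, since otherwise depth-first search is $O(1)$-competitive.

\section{Fractional Allocations}
\label{sec:fractional}

This section defines the allocations that the algorithm maintains.
Its two lemmas are direct calculations, which we carry out in Appendix~\ref{app:fractional}.

Let $s=8\ln k$, fix a parameter $A$ with $3\le A\le s^{1/3}$, and set
\[
\varepsilon=\frac As~,\qquad
\theta=\frac{\sqrt\varepsilon}{48}~,\qquad
\tau=\frac{96}{\theta\varepsilon}=4608\,\varepsilon^{-3/2}~,\qquad
w=\frac{k e^{-A}}{2}~.
\]
Then $\varepsilon\le1$, $s/\tau\le1/4608$, and $1\le w\le k$.

A \emph{skeleton} is a subtree $S$ of $T$ that contains $o$.
Its vertices without children in $S$ are \emph{sites}, and the others are \emph{inner}.
Each $v\in S$ has a \emph{price} $H_v\ge0$, and inner vertices have price at least $1$.
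The prices determine the \emph{share} $q_v$ and the \emph{mass} $x_v$ of each $v\in S$ with parent $u$:
\[
q_v=\Big(\frac{H_u}{1+H_v}\Big)^{s}~,\qquad x_v=x_u\,q_v~,\qquad x_o=1~.
\]
The prices are \emph{valid} if the shares of the children of each inner vertex sum to at most $1$.
In that case, the masses of any set of vertices, none an ancestor of another, sum to at most $1$.

For intuition, suppose that all these sums equal $1$.
Then $x$ is the unit flow from $o$ to the sites that minimizes $\sum_{v\ne o}x_v^{1+1/s}+\sum_{\text{sites }a}H_ax_a^{1+1/s}$, and $H_o$ is the minimum value.
Thus $H_u$ is a regularized distance from $u$ to the remaining work.

\begin{lemma}
\label{lem:prices}
Valid prices have the following properties.
\begin{enumerate}
\item (Depth) For every site $a$, we have $H_o\le D+H_a$.
\item (Monotonicity) The mass of a site $a$ does not decrease when other prices increase. Raising $H_a$ by $1/\tau$ divides it by at most $2$.
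\item (Radius) If all masses are at least $1/k$, every vertex of $S\cap T_u$ is within distance $2H_u$ of $u$.
\item (Smoothness) Let $v\in S$ have parent $u$. Raise $H_u$ by $\sigma_u/\tau$ and $H_v$ by $\sigma_v/\tau$, where $\sigma_u,\sigma_v\in[0,1]$, and let $q_v^+$ be the new share. Put
\[
g_v=\sigma_u-q_v^{1/s}\sigma_v\in[-1,1]~,\qquad \eta=\frac{s}{\tau H_u+\sigma_u}\le\frac{1}{4608H_u}~.
\]
Then $q_v^+-q_v$ has the sign of $g_v$, and
\[
q_v^+-q_v\le q_v\big(\eta g_v+2\eta^2g_v^2\big)~,\qquad |q_v^+-q_v|\le2\eta\,q_v|g_v|~.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem:psi}
Let $\psi(y)=e^y-1-y$. For every real $y$,
\[
\psi(y)\ge\frac{y^2}{2+|y|}~,\qquad
e^y\le2+2\psi(y)~,\qquad
\frac{\psi(y)}4+\frac{\varepsilon}{2}e^y\ge4\theta|y|~.
\]
\end{lemma}

\section{Deterministic Exploration}
\label{sec:algorithm}

This section gives the algorithm and proves the upper bound.

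\begin{theorem}
\label{thm:upper}
For every $A$ with $3\le A\le(8\ln k)^{1/3}$, a deterministic algorithm explores every tree in
\[
O\bigg(e^{2A}\,\frac nk+\Big(\frac{\ln k}{A}\Big)^{3/2}D\bigg)
\]
rounds. In particular:
\begin{enumerate}
\item for $A=\frac12\ln\ln k$, it is $O\big((\log k/\log\log k)^{3/2}\big)$-competitive; and
\item for $A=3$, it takes $O(n/k+D\log^{3/2}k)$ rounds.
\end{enumerate}
\end{theorem}

The algorithm works in \emph{steps}, each consisting of an update of the skeleton and two rounds of movement.
Section~\ref{sec:greedy} defines the update.
It shows that, outside $O(\tau D)$ steps, substantial mass lies where there is work to do (Lemma~\ref{lem:fractional}).
Section~\ref{sec:rounding} turns this mass into $k$ trajectories (Lemma~\ref{lem:rounding}).
Section~\ref{sec:robots} lets the robots follow the trajectories and completes the proof.

\subsection{Greedy Pricing Algorithm}
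\label{sec:greedy}

An increase in a share takes effect only after a delay, because robots have to travel.
Each non-root $v\in S$ therefore also has a \emph{backlog} $b_v$, which will bound the part of $q_v$ that has not yet arrived.
A superscript $+$ denotes a value after the prices are raised.

\begin{algorithm}{Greedy Pricing Algorithm}
Start with $S=\{o\}$ and $H_o=0$. In every step:
\begin{enumerate}[itemsep=3pt]
\item \textbf{Prune.} Stop if $o$ is finished. Otherwise delete all finished vertices from $S$.
For a visited site $a$, let $d_a\ge1$ be its number of unfinished children in $T$.
A site is \emph{ready} if it is visited and $wx_a\ge2d_a$, and \emph{held} otherwise.
\item \textbf{Raise.} From the sites upward, choose speeds $\sigma_v$ and set $H_v^+=H_v+\sigma_v/\tau$.
Ready sites have speed $1$ and held sites have speed $0$.
An inner vertex $u$ takes the largest $\sigma_u\in[0,1]$ for which its children $v\in S$ satisfy
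\[
\sum_v\big(q_v^++\theta b_v^+\big)\le1~,\quad\text{where}\quad
b_v^+=\Big(1-\frac1{16H_u}\Big)b_v+2\big(q_v^+-q_v\big)_+~.
\]
\item \textbf{Expand.} For each site $a$ whose price $H_a$ is now at least $1$, add its $d_a$ unfinished children to $S$.
Each gets backlog $0$ and price $d_a^{1/s}H_a-1$, and hence share $1/d_a$.
\end{enumerate}
\end{algorithm}

An inner vertex is visited and has all its unfinished children in $S$.
So pruning never turns an inner vertex into a site, and no strict descendant of a site has ever been in $S$.
The next lemma is an induction over the steps, deferred to Appendix~\ref{app:algorithm}.

\begin{lemma}
\label{lem:invariants}
The algorithm is well defined, and the following hold after each pruning and at the end of each step.
\begin{enumerate}
\item Sites have price less than $1$, and inner vertices have price at least $1$.
\item The children of each inner vertex satisfy $\sum_v(q_v+\theta b_v)\le1$ and $0\le b_v\le q_v/4$.
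\item All masses are at least $1/w$. Hence there are at most $w$ sites.
\end{enumerate}
\end{lemma}

From now on, the values in a step are those after pruning and before raising.
Define the \emph{settled mass} by $z_o=1$ and $z_v=z_u(q_v-b_v)$, where $u$ is the parent of $v$.
Thus $0\le z_v\le x_v$.
A step is \emph{fast} if $\sigma_o>1/2$, and \emph{slow} otherwise.

\begin{lemma}
\label{lem:fractional}
However the robots move, at most $2\tau(D+1)$ steps are fast.
In every slow step,
\[
\sum_{a\text{ held}}z_a\ \ge\ e^{-A}~.
\]
\end{lemma}

\begin{proof}
A fast step raises $H_o$ by more than $1/(2\tau)$, and $H_o\le D+1$ by Lemmas~\ref{lem:prices} and~\ref{lem:invariants}.
This proves the first claim.
For the second, we show that every inner vertex $u$ with $\sigma_u<1$ satisfies
\begin{equation}
\label{eq:local}
e^{-A\sigma_u}\ \le\ \sum_v(q_v-b_v)\,q_v^{-2\varepsilon}\,e^{-A\sigma_v}~,
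\end{equation}
where $v$ ranges over the children of $u$ in $S$.

\paragraph{Tightness of the Greedy Choice.}
Let $\delta=1-\sum_vq_v$ and $\beta=\sum_vb_v$, so that $\delta\ge\theta\beta$.
Since $\sigma_u<1$ is maximal, continuity gives $\sum_v(q_v^++\theta b_v^+)=1$. That is,
\[
\delta-\theta\beta+\frac{\theta\beta}{16H_u}\ =\ \sum_v\Big(q_v^+-q_v+2\theta\big(q_v^+-q_v\big)_+\Big)~.
\]
Take $\eta$ and $g_v$ from Lemma~\ref{lem:prices}, let $y_v=Ag_v$, and multiply the equation by $A/\eta$.
Since $A/\eta\ge\varepsilon\tau H_u=96H_u/\theta$, the left side becomes at least $2(\delta-\theta\beta)+6\beta\ge2(\delta+2\beta)$.
Smoothness bounds the right side, and we obtain
\begin{equation}
\label{eq:tight}
2(\delta+2\beta)\ \le\ \sum_vq_v\Big(y_v+4\theta(y_v)_++\frac{2\eta}{A}y_v^2\Big)~.
\end{equation}
As $|y_v|\le A$, Lemma~\ref{lem:psi} gives $\frac{2\eta}Ay_v^2\le\frac{2\eta(2+A)}A\psi(y_v)\le\psi(y_v)/4$.

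Let $v^*$ be a child with the largest share.
We claim that
\begin{equation}
\label{eq:light}
\delta+2\beta\ \le\ \sum_vq_v\Big(y_v+\frac{\psi(y_v)}4\Big)+4\theta\sum_{v\ne v^*}q_v|y_v|~.
\end{equation}
If $y_{v^*}\le0$, this is immediate from~\eqref{eq:tight}.
Otherwise, substitute $y+4\theta y_+=(1+4\theta)y+4\theta(-y)_+$ in~\eqref{eq:tight} and divide by $1+4\theta\in[1,2]$.

\paragraph{Paying for Reconfiguration by Sublinearity.}
By Lemma~\ref{lem:psi} and $b_v\le q_v/4$, we have $b_ve^{y_v}\le2b_v+q_v\psi(y_v)/2$.
Together with~\eqref{eq:light}, this gives
\[
\sum_v(q_v-b_v)e^{y_v}
\ \ge\ 1-\delta-2\beta+\sum_vq_v\Big(y_v+\frac{\psi(y_v)}2\Big)
\ \ge\ 1+\sum_{v\ne v^*}q_v\Big(\frac{\psi(y_v)}4-4\theta|y_v|\Big)~.
\]
Now multiply each term on the left by $q_v^{-\varepsilon}\ge1$.
For $v\ne v^*$ we have $q_v\le1/2$, so the term grows by at least $\frac34q_v\cdot\varepsilon\ln2\cdot e^{y_v}\ge\frac\varepsilon2q_ve^{y_v}$.
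The last inequality of Lemma~\ref{lem:psi} therefore yields
\[
\sum_v(q_v-b_v)\,q_v^{-\varepsilon}e^{y_v}\ \ge\ 1~.
\]
Finally, $1-q_v^{1/s}\le\frac1s\ln\frac1{q_v}$ implies $e^{y_v}\le q_v^{-\varepsilon}e^{A(\sigma_u-\sigma_v)}$.
This proves~\eqref{eq:local}.

\paragraph{From the Root to the Sites.}
Let $G_v=z_vx_v^{-2\varepsilon}e^{-A\sigma_v}$.
By~\eqref{eq:local}, $G_u\le\sum_vG_v$ for every inner $u$ with $\sigma_u<1$.
Starting at $o$, apply this inequality until only held sites and vertices of speed $1$ remain.
The remaining vertices have total settled mass at most $1$, and each has $x_v^{-2\varepsilon}\le k^{2\varepsilon}=e^{A/4}$.
Hence
\[
e^{-A\sigma_o}=G_o\ \le\ e^{A/4}\Big(e^{-A}+\sum_{a\text{ held}}z_a\Big)~.
\]
If $\sigma_o\le1/2$, the sum is at least $e^{-3A/4}-e^{-A}$, which is at least $e^{-A}$ because $A\ge3$.
\end{proof}

\subsection{Online Rounding}
\label{sec:rounding}

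We first realize the settled mass by a single random token.
We then round its distribution to $k$ deterministic trajectories, called \emph{slots}.
The token is never sampled: the algorithm uses only its distribution.
In particular, for a fixed tree, the skeleton and the prices evolve deterministically.

Each inner vertex $u$ has a random \emph{pointer} $P_u$, which equals the child $v$ with probability $q_v$ and is void with the remaining probability.
The pointer is drawn when $u$ is expanded, and becomes void if its target is pruned.
When prices are raised, it is updated by a maximal coupling, so it \emph{switches to $v$} with probability $(q_v^+-q_v)_+$.
Different vertices use independent randomness.

Each $v\in S$ has a \emph{token} $X_v$, which stays at $v$ while $v$ is a site.

\begin{algorithm}{Pursuit Rounding}
In every step, after the expansions:
\begin{itemize}[itemsep=3pt]
\item Process the inner vertices $u$ from the bottom up.
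If $P_u=v$, move $X_u$ one edge toward the new position of $X_v$, unless it is already there.
If $P_u$ is void, $X_u$ stays.
\item Move the slots so that, for every vertex $v$ of $T$, exactly $\lfloor k\Pr[X_o\in T_v]\rfloor$ of them lie in $T_v$.
\end{itemize}
\end{algorithm}

Tokens and slots only occupy vertices that are or have been in $S$, and $X_u$ stays in $T_u$.

\begin{lemma}
\label{lem:rounding}
Pursuit Rounding can be carried out so that in every step:
\begin{enumerate}
\item each slot crosses at most one edge; and
\item before the slots move, each site $a$ carries at least $\lfloor kz_a\rfloor$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(Movement)~}
Let $X,X'$ be consecutive positions of $X_o$, and let $N_v,N'_v$ be the corresponding numbers of slots in $T_v$.
Fix a vertex $u$, and let $v$ range over its children.
Since $X$ and $X'$ are equal or adjacent, the events $\{X\in T_v\text{ or }X'\in T_v\}$ are disjoint, and each implies $X,X'\in T_u$.
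The floor function is monotone and superadditive, so
\[
\sum_v\max\{N_v,N'_v\}\ \le\ \min\{N_u,N'_u\}~.
\]
Across the edge above each vertex $v$, send $|N'_v-N_v|$ slots in the required direction.
The number that must leave $u$ is $(N_u-N'_u)_++\sum_v(N'_v-N_v)_+$.
By the displayed inequality, this is at most $N_u-\sum_vN_v$, the number of slots at $u$.

\medskip\noindent
\emph{(Coverage)~}
Let $u$ be inner with current price $H$, and let $\Delta=\lfloor4H\rfloor$.
Say that $u$ is \emph{locked on $v$} if $P_u=v$ and the pointer did not switch to $v$ in the previous $\Delta$ steps.
The initial draw does not count as a switch.

We claim that $X_u=X_v$ if $u$ is locked on $v$.
Once the two tokens meet, they stay together while $P_u=v$.
If $u$ was expanded in the previous $\Delta$ steps, they met in the first move.
Otherwise $X_u$ has pursued $X_v$ for $\Delta$ moves.
In a tree, the pursued token cannot get behind the pursuer without meeting it.
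So if they have not met, these $\Delta$ moves followed by the path to $X_v$ form a simple path of length greater than $4H$.
This is impossible.
Indeed, by the radius property and since $H_u$ never decreases, all vertices of $T_u$ that have ever been in $S$ are within distance $2H$ of $u$.

Next we bound the probability of being locked.
In the previous $\Delta$ steps, the price of $u$ was at least $H-\Delta/\tau\ge H/2$.
Each increment $2(q_v^+-q_v)_+$ added to $b_v$ in those steps has since been multiplied by at least $1-\Delta/(8H)\ge1/2$.
Hence $b_v$ is at least the sum of the probabilities of switching to $v$ in those steps.
It follows that $u$ is locked on $v$ with probability at least $q_v-b_v$.

If every strict ancestor of a site $a$ is locked on its child toward $a$, then $X_o=X_a=a$.
These events concern different pointers and are independent, so $\Pr[X_o=a]\ge z_a$.
No slot lies strictly below a site, and the claim follows.
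\end{proof}

\subsection{Moving the Robots}
\label{sec:robots}

Pair each robot with a slot.
A robot moves twice per step, so it can leave its slot to search and catch up afterwards.
It is always either \emph{following} or \emph{digging}, and is initially following.

\begin{algorithm}{Follow and Dig}
In each of the two rounds of a step, process the robots in a fixed order.
A vertex is \emph{available} if it is unvisited and has not been claimed in this round.
\begin{itemize}[itemsep=3pt]
\item A following robot at a held site with an available child starts digging immediately.
Any other following robot moves one edge toward the new position of its slot, unless it is already there.
\item A digging robot claims an available child of its current vertex and moves there.
If there is none, it moves to the parent.
It resumes following when it is back where it started digging.
\end{itemize}
\end{algorithm}

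\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Call a robot \emph{busy} in a step if it makes a digging move or begins the step away from its slot.
We count the pairs of a step and a busy robot in two ways.

\paragraph{Upper Bound.}
Each vertex is claimed at most once, and each upward digging move retraces a downward one.
So there are at most $2n$ digging moves.
Consider the distance from a robot to its slot.
It grows by at most $3$ in a step in which the robot digs.
In any other step it stays zero or drops by at least $1$.
There are therefore at most $2n+3\cdot2n=8n$ busy pairs.

\paragraph{Lower Bound.}
First, if a child $v$ of a site is visited and unfinished, then $T_v$ contains a digging robot.
To see this, take a visited $v'\in T_v$ with an unvisited child.
Following robots stay on vertices that have been in $S$, so $v'$ was first visited by a digging robot.
That robot cannot have moved up from $v'$ yet.

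Consider a slow step and a held site $a$.
If the robots of all slots at $a$ are busy, this accounts for at least $\lfloor kz_a\rfloor$ busy robots, by Lemma~\ref{lem:rounding}.
Otherwise, some following robot stands at $a$ and finds no available child in the first round.
Then $a$ is visited, and each unfinished child of $a$ is either claimed in that round or has a digging robot in its subtree.
So at least $d_a$ busy robots begin the step in $T_a$.
Since $a$ is held, $d_a>wx_a/2\ge\frac w{2k}\lfloor kz_a\rfloor$.

In both cases $a$ accounts for at least $\frac w{2k}\lfloor kz_a\rfloor$ busy robots.
Each robot is counted at most twice, once through its slot and once through its position.
By Lemma~\ref{lem:fractional}, and since there are at most $w$ sites, the number of busy robots is at least
\[
\frac w{4k}\sum_{a\text{ held}}\lfloor kz_a\rfloor\ \ge\ \frac w{4k}\big(ke^{-A}-w\big)\ =\ \frac{ke^{-2A}}{16}~.
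\]

Comparing the two bounds, at most $128e^{2A}n/k$ steps are slow.
At most $2\tau(D+1)$ steps are fast, and each step takes two rounds.
Hence $\ALG\le256e^{2A}n/k+4\tau(D+1)$, where $\tau=O\big((\ln k/A)^{3/2}\big)$.
\end{proof}

\section{Hardness for Randomized Exploration}
\label{sec:hardness}

This section shows that the ratio in Theorem~\ref{thm:upper} cannot be improved, even with randomization.
Its notation is independent of Sections~\ref{sec:fractional} and~\ref{sec:algorithm}.

\begin{theorem}
\label{thm:lower}
There is a distribution over trees with $\E[\OPT]=O(k)$ on which every algorithm has
\[
\E[\ALG]=\Omega\bigg(k\Big(\frac{\log k}{\log\log k}\Big)^{3/2}\bigg)~.
\]
Hence every randomized algorithm has competitive ratio $\Omega\big((\log k/\log\log k)^{3/2}\big)$.
\end{theorem}

The distribution does not depend on the algorithm.
We may therefore fix the algorithm's random choices and treat it as deterministic.
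We let the robots stand still once the tree is explored.

\paragraph{Random Tree Instance.}
The root has $k$ children.
Every potential non-root vertex has an independent uniform sign in $\{-1,+1\}$.
A vertex of depth less than $k$ has two children if its sign is $+1$, and none otherwise.
Vertices of depth $k$ are leaves.
Let $V$ be the set of non-root vertices.

We need the following facts about the untruncated branching process, proved in Appendix~\ref{app:hardness}.

\begin{lemma}
\label{lem:gw}
Grow a tree $G$ from one vertex, giving each vertex zero or two children with equal probability, independently.
Let $Z_i$ be the number of vertices at depth $i$.
\begin{enumerate}
\item $\E[Z_i]=1$ and $\E[Z_i^2]=i+1$.
\item $\E\big[|G|\cdot\mathbf 1\{G\text{ has height exactly }r\}\big]\ge1/4$ for every $r\ge21$.
\end{enumerate}
\end{lemma}

Each of the $k$ levels of $V$ thus has mean size $k$ and second moment at most $2k^2$.
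So $\E|V|=k^2$, $\E|V|^2\le2k^4$, and $\E[\OPT]=O(k)$.

The \emph{frontier} is the set of unvisited vertices whose parent is visited.
A \emph{discovery} is a first visit.
The sign of an unvisited vertex is independent of everything the team has seen, and its discovery changes the size of the frontier by that sign, or by $-1$ at depth $k$.
Hence the size of the frontier is a non-negative supermartingale that starts at $k$.
Likewise, once $u$ joins the frontier, the size of the frontier within $T_u$ is a non-negative supermartingale that starts at $1$.

\paragraph{Scales and Cells.}
Let $K=100$.
Fix an integer constant $B\ge21$ so large that $\pi=(14/15)^{\lfloor(B-1)/208\rfloor}$ satisfies $2B\pi\le1/K$.
Set
\[
J=\Big\lfloor\log_B\frac k4\Big\rfloor~,\quad
\lambda=\bigg\lfloor\sqrt{\frac J{12\ln J}}\bigg\rfloor~,\quad
\tau=\frac{\lambda^3}{72K^5B^3}~,\quad
R_j=B^j~,\quad L_j=\lambda B^j~.
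\]
Then $\tau=\Theta\big((\log k/\log\log k)^{3/2}\big)$.
As $k$ is large, there is a multiple $t^\star$ of $L_J$ in $[\tau k/2,\tau k]$.
We will show that, with constant probability, exploration is incomplete after $t^\star$ rounds.

Define three measures on $U=V\times[t^\star]$:
\begin{itemize}[itemsep=1pt]
\item $\md(a,t)=1$ if $a$ is discovered in round $t$, and $0$ otherwise;
\item $\mm(a,t)$ is the number of robots at $a$ at the end of round $t$;
\item $\mf(a,t)=1$ if $a$ is in the frontier at the start of round $t$, and $0$ otherwise.
\end{itemize}
They satisfy
\begin{equation}
\label{eq:totals}
\md\le\mm~,\qquad\md\le\mf~,\qquad\E[\md(U)]\le k^2~,\qquad\mm(U)\le\tau k^2~,\qquad\E[\mf(U)]\le\tau k^2~.
\end{equation}

For $0\le j\le J$, cut $[t^\star]$ into consecutive \emph{$j$-blocks} of length $L_j$.
For $j\in[J]$, a \emph{cell of scale $j$} is a set $C=T_u\times I$ with $\md(C)>0$, where $u\in V$, $R_j\le h(u)<2R_j$, and $I$ is a $j$-block.
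We call $u$ its \emph{top}, and write $\cC_j$ for the set of these cells.
Distinct cells whose tops have the same height are disjoint.
So each point of $U$ lies in at most $R_j$ cells of scale $j$.

Cutting $I$ into $(j-1)$-blocks divides $C$ into \emph{slices} $C_1,\dots,C_B$, in order of time.
For $\mu\in\{\md,\mm,\mf\}$, let $\mu_C$ be the probability vector $(\mu(C_i)/\mu(C))_{i\in[B]}$.
The \emph{traffic} and the \emph{defect} of $C$ are
\[
\phi(C)=\frac{\mm(\{u\}\times I)}{\mm(C)}~,\qquad
\delta(C)=\KL(\md_C\|\mm_C)+\KL(\md_C\|\mf_C)+R_j\,\phi(C)~.
\]

\begin{lemma}
\label{lem:scale}
There is a scale $j\in[J]$ with $\E\sum_{C\in\cC_j}\md(C)\,\delta(C)\le R_jk^2/\lambda^2$.
\end{lemma}

\begin{proof}
For a partition $\cP$ of $U$ and a measure $\mu\ge\md$, define
\[
\Lambda(\cP,\mu)=\sum_{C\in\cP:\ \md(C)>0}\md(C)\ln\frac{\mu(C)}{\md(C)}~.
\]
This is non-negative and monotone in $\mu$.
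Splitting a class $C$ lowers it by exactly $\md(C)$ times the divergence between the distributions that $\md$ and $\mu$ induce on the parts.
In particular, refinement never increases it.
By $\ln x\le\ln\tau+x/\tau$, every partition satisfies
\[
\Lambda(\cP,\mu)\ \le\ M(\mu)~,\qquad\text{where}\quad M(\mu)=\md(U)\ln\tau+\mu(U)/\tau~.
\]

For $r\ge0$, partition $V$ into the maximal subtrees of height at most $r$ and the singletons of height greater than $r$.
Let $\cP(r,j)$ be the product of this partition with the partition into $j$-blocks.
Decreasing $r$ or $j$ refines $\cP(r,j)$.
Every cell of scale $j$ whose top has height $r$ is a class of $\cP(r,j)$.

\paragraph{Divergences.}
Choose any integers $r_j\in[R_j,2R_j)$, and consider the successive refinements
\[
\cP(r_J,J),\quad\cP(r_J,J-1),\quad\cP(r_{J-1},J-1),\quad\cP(r_{J-1},J-2),\quad\dots,\quad\cP(r_1,0)~.
\]
Passing from $\cP(r_j,j)$ to $\cP(r_j,j-1)$ splits each cell whose top has height $r_j$ into its slices.
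For $\mu\in\{\mm,\mf\}$, the total decrease of $\Lambda$ along the sequence is at most $M(\mu)$.
Averaging over the choices of the $r_j$ gives
\[
\sum_{j\in[J]}\frac1{R_j}\sum_{C\in\cC_j}\md(C)\,\KL(\md_C\|\mu_C)\ \le\ M(\mu)~.
\]

\paragraph{Traffic.}
Let $\mu_r$ be the sum of $\md$ and the restriction of $\mm$ to vertices of height at most $r$.
Let $R_j\le r<2R_j$, and let $C=T_u\times I$ be a cell with $h(u)=r$.
Then $\mu_r(C)\le2\mm(C)$ and $\mu_r(C)-\mu_{r-1}(C)=\mm(\{u\}\times I)$.
Hence $\ln(\mu_r(C)/\mu_{r-1}(C))\ge\phi(C)/2$, and
\[
\Lambda\big(\cP(r,j),\mu_r\big)-\Lambda\big(\cP(r,j),\mu_{r-1}\big)\ \ge\ \frac12\sum_{C\in\cC_j:\ \text{top of height }r}\md(C)\,\phi(C)~.
\]
List all such pairs $(r,j)$ by decreasing $r$.
If $(r',j')$ comes after $(r,j)$, then $\Lambda(\cP(r',j'),\mu_{r'})\le\Lambda(\cP(r,j),\mu_{r-1})$.
The differences therefore sum to at most $M(\md+\mm)$, so
\[
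\sum_{j\in[J]}\sum_{C\in\cC_j}\md(C)\,\phi(C)\ \le\ 2M(\md+\mm)~.
\]

Add the three bounds and take expectations.
By~\eqref{eq:totals} and $1\le\tau\le J^{3/2}$,
\[
\sum_{j\in[J]}\frac1{R_j}\E\sum_{C\in\cC_j}\md(C)\,\delta(C)\ \le\ (4\ln\tau+6)k^2\ \le\ 12k^2\ln J\ \le\ \frac{Jk^2}{\lambda^2}~.
\]
One of the $J$ terms is at most $k^2/\lambda^2$.
\end{proof}

Fix this scale $j$, which is not random, and write $R=R_j$ and $L=L_j=\lambda R$.
Let $V'$ be the set of vertices in $V$ of depth at most $k/2$, and let $\cC$ be the set of cells of scale $j$ with top in $V'$.
Since $2R\le k/2$, no cell of $\cC$ contains a vertex of depth $k$.

For $u\in V'$, let $Y_u$ count the vertices of $T_u$ at distance less than $2R$ from $u$.
By Lemma~\ref{lem:gw} and Cauchy--Schwarz, conditional on $u$ being in the tree,
\begin{equation}
\label{eq:Y}
\E[Y_u]=2R~,\qquad\E[Y_u^2]\le8R^3~.
\end{equation}

For $C\in\cC$, let $d_i=\md(C_i)$ be the number of discoveries in slice $i$.
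Let $f_i=B\,\mf(C_i)/L$ be the average size of the frontier in that slice.
Call $C$ \emph{flat} if, for all $i\in[B]$,
\[
d_1/2\le d_i\le2d_1\qquad\text{and}\qquad|f_i-f_1|\le\sqrt{d_1}~.
\]

\begin{lemma}
\label{lem:flat}
Flat cells contain few discoveries: $\E\sum_{C\in\cC\text{ flat}}\md(C)\le Rk^2/K$.
\end{lemma}

\begin{proof}
Fix a potential vertex $u$ of depth at most $k/2$ and a $j$-block $I$, and let $C=T_u\times I$.
Condition on the history up to the end of the first slice.
This determines $d=d_1$ and $f_1$.
A flat cell has $d\ge1$, so assume this.

List the signs of the vertices of $T_u$ discovered later in $I$, in order of discovery, with ties broken by a fixed rule.
Extend the list by fresh signs.
Each vertex is selected before its sign is seen, so the list is independent and uniform.
Let $W_0,W_1,\dots$ be the random walk with these increments, started at the current size of the frontier in $T_u$.

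Cut the walk into stretches of $104d$ increments.
The \emph{tail} of a stretch is the closed interval of indices spanned by its last $4d$ increments.
A stretch \emph{escapes} if $W$ stays above $f_1+\sqrt d$ throughout the tail, or stays below $f_1-\sqrt d$ throughout the tail.

Given the earlier stretches, each stretch escapes with probability at least $1/15$.
By symmetry, suppose that it starts at or above $f_1$.
The sum $X$ of its first $100d$ increments has $\E X^4\le3(\E X^2)^2$.
The Paley--Zygmund inequality gives $\Pr[X^2>25d]\ge3/16$, and hence $\Pr[X>5\sqrt d]\ge3/32$.
By Kolmogorov's maximal inequality, the next $4d$ increments keep the walk within distance less than $4\sqrt d$ with probability at least $3/4$.
The product $9/128$ exceeds $1/15$.

Now suppose that $C$ is a flat cell of $\cC$.
Let $Q_1=0$ and $Q_i=d_2+\dots+d_i$.
At the start of any round of slice $i\ge2$, the size of the frontier in $T_u$ is $W_\ell$ for some $\ell\in[Q_{i-1},Q_i]$.
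So $f_i$ lies between the minimum and the maximum of $W$ on this interval.
These intervals have length at most $2d$, and $Q_B\ge(B-1)d/2$.
The tail of each of the first $\lfloor(B-1)/208\rfloor$ stretches therefore contains one of them.
Since $|f_i-f_1|\le\sqrt d$, none of these stretches escapes.
Thus the conditional probability that $C$ is a flat cell of $\cC$ is at most $\pi$.

Let $d'$ count the discoveries in the first slice at distance less than $2R$ from $u$.
It is determined by the history, and a flat cell of $\cC$ has $\md(C)\le2Bd=2Bd'$.
For fixed $u$, the sum of $d'$ over all blocks is at most $Y_u$.
By~\eqref{eq:Y} and $\E|V'|\le k^2/2$, the expectation in the lemma is at most $2B\pi\cdot2R\cdot k^2/2\le Rk^2/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We show that $\Pr[\ALG>t^\star]>10^{-5}$, which implies $\E[\ALG]=\Omega(\tau k)$.
Suppose otherwise.
We derive incompatible bounds on $\Sigma=\E\sum_{C\in\cC}\md(C)$.

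\paragraph{Lower Bound.}
Let $F$ be the sum of $|T_u|$ over all $u\in V'$ with $R\le h(u)<2R$.
The truncation at depth $k$ does not affect $F$.
Since $R\ge21$, Lemma~\ref{lem:gw} gives $\E[F]\ge k\lfloor k/2\rfloor R/4\ge Rk^2/9$.
We always have $F\le R|V|$, and $\sum_{C\in\cC}\md(C)=F$ when $\ALG\le t^\star$.
By Cauchy--Schwarz,
\[
\Sigma\ \ge\ \frac{Rk^2}9-R\sqrt{2k^4\cdot10^{-5}}\ \ge\ \frac{Rk^2}{10}~.
\]

\paragraph{Upper Bound.}
Three kinds of exceptional cells contribute little to $\Sigma$.
\begin{enumerate}
\item Cells with $\delta(C)>K/\lambda^2$ contribute at most $Rk^2/K$, by Lemma~\ref{lem:scale}.
\item Cells with $\mf(C)>K\tau\,\md(C)$ contribute at most $R\E[\mf(U)]/(K\tau)\le Rk^2/K$.
\item Cells with $\mf(C)>K^2RL$ contribute at most $2Rk^2/K$.
Indeed, if $u$ is the top of such a cell, the frontier in $T_u$ has more than $K^2R$ vertices at some time.
Given that $u$ is in the tree, this has probability at most $1/(K^2R)$, by the maximal inequality for non-negative supermartingales.
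By~\eqref{eq:Y} and Cauchy--Schwarz, the conditional contribution of $u$ is at most $\sqrt{8R^3/(K^2R)}\le3R/K$.
Finally, $\E|V'|\le k^2/2$.
\end{enumerate}

We claim that every other cell $C=T_u\times I$ of $\cC$ is flat.
A robot that enters or leaves $T_u$ passes through $u$.
So the numbers of robots in $T_u$ at the ends of any two rounds of $I$ differ by at most $\mm(\{u\}\times I)=\phi(C)\,\mm(C)$.
Each entry of $\mm_C$ therefore differs from $1/B$ by at most
\[
L\,\phi(C)=\lambda R\,\phi(C)\le\lambda\,\delta(C)\le K/\lambda~.
\]
By Pinsker's inequality, each entry of $\md_C$ is within $K/\lambda$ of the corresponding entries of $\mm_C$ and $\mf_C$.
Hence all entries of $\md_C$ and $\mf_C$ are within $3K/\lambda$ of $1/B$.

For large $k$ we have $3K/\lambda\le1/(3B)$.
This gives $d_1/2\le d_i\le2d_1$ and $d_1\ge\md(C)/(2B)$.
Moreover, since $C$ is of neither the second nor the third kind,
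\[
|f_i-f_1|^2\ \le\ \Big(\frac{6K}\lambda\cdot\frac{B\,\mf(C)}L\Big)^2
\ \le\ \frac{36K^2B^2}{\lambda^2}\cdot\frac{K\tau\,\md(C)\cdot K^2RL}{L^2}
\ =\ \frac{\md(C)}{2B}\ \le\ d_1~.
\]
So $C$ is flat.

Together with Lemma~\ref{lem:flat}, we get $\Sigma\le5Rk^2/K=Rk^2/20$, contradicting the lower bound.
\end{proof}

\begin{remark}[Additive Terms]
\upshape
The bound on the ratio persists if we only require $\E[\ALG]\le\Gamma\cdot\OPT+c$ for a positive integer $c$ depending on $k$.
Run such an algorithm on a copy of $T$ in which each edge is subdivided into $c+1$ edges.
Keep each real robot at its simulated position if that is an original vertex, and otherwise at an endpoint of the original edge containing it.
Two real rounds simulate $c$ rounds: one to visit the other endpoint, which reveals everything the simulation can learn, and one to restore the invariant.
The resulting algorithm is $(4\Gamma+4)$-competitive with no additive term.
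\end{remark}

\appendix

\section{Deferred Proofs from Section~\ref{sec:fractional}}
\label{app:fractional}

\subsection{Proof of Lemma~\ref{lem:prices}}

\emph{(Depth)~}
Since $q_v\le1$, we have $H_u\le1+H_v$ along every edge of $S$.
Sum this along the path from $o$ to $a$.

\medskip\noindent
\emph{(Monotonicity)~}
The claim is trivial for $a=o$.
Otherwise,
\[
x_a^{1/s}=\frac{H_o}{1+H_a}\prod_v\frac{H_v}{1+H_v}~,
\]
where $v$ ranges over the vertices strictly between $o$ and $a$.
This is non-decreasing in every price other than $H_a$.
Raising $H_a$ by $1/\tau$ divides $x_a$ by at most $(1+1/\tau)^s\le2$.

\medskip\noindent
\emph{(Radius)~}
If $v$ has parent $v'$, then $x_{v'}^{1/s}H_{v'}=x_v^{1/s}(1+H_v)$.
So the non-negative quantity $x_v^{1/s}H_v$ drops by $x_v^{1/s}\ge k^{-1/s}=e^{-1/8}>1/2$ when we descend to $v$.
At $u$ it is at most $H_u$.

\medskip\noindent
\emph{(Smoothness)~}
Let $N=\tau H_u+\sigma_u$.
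Substituting $1+H_v=q_v^{-1/s}H_u$ gives
\[
q_v^+=q_v\bigg(\frac{\tau H_u+\sigma_u}{\tau H_u+q_v^{1/s}\sigma_v}\bigg)^s=q_v\Big(1-\frac{g_v}N\Big)^{-s}~.
\]
The function $g\mapsto(1-g/N)^{-s}$ is increasing, with value $1$ and derivative $\eta$ at $0$.
On $[-1,1]$, its second derivative $\frac{s(s+1)}{N^2}(1-g/N)^{-s-2}$ lies in $[0,4\eta^2]$.
Taylor's theorem gives the claims. \qed

\subsection{Proof of Lemma~\ref{lem:psi}}

For $y\ge0$, the first inequality follows from $\psi(y)\ge y^2/2$.
For $y=-z<0$, it is equivalent to $(2+z)e^{-z}-2+z\ge0$.
The left side vanishes at $0$ and has derivative $1-(1+z)e^{-z}\ge0$.

The second inequality is equivalent to $2y\le e^y$.

For the third, recall that $4\theta=\sqrt\varepsilon/12$.
If $|y|\ge1$, then $\psi(y)/4\ge|y|/12$.
If $|y|\le1$, the left side is at least $y^2/12+\varepsilon/6\ge\sqrt\varepsilon\,|y|/12$. \qed

\section{Deferred Proof from Section~\ref{sec:algorithm}}
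\label{app:algorithm}

\subsection{Proof of Lemma~\ref{lem:invariants}}

The invariants hold initially, and pruning preserves them.

\medskip\noindent
\emph{(Raise)~}
The choice $\sigma_u=0$ gives $q_v^+\le q_v$ and $b_v^+\le b_v$, so it is feasible.
The feasible speeds form a closed set, so a largest one exists.
The constraint on $\sum_v(q_v+\theta b_v)$ is preserved by definition.
Smoothness and $\eta\le1/(4608H_u)$ give
\[
0\ \le\ b_v^+\ \le\ \frac{q_v}4-\frac{q_v}{64H_u}+4\eta q_v\ \le\ \frac{q_v}4-\frac{\eta q_v}2\ \le\ \frac{q_v^+}4~.
\]
By monotonicity, held sites lose no mass, and a ready site $a$ keeps mass at least $d_a/w\ge1/w$.
An inner vertex has at least the mass of any site below it.

\medskip\noindent
\emph{(Expand)~}
Only a ready site $a$ can have reached price $1$, so $1\le H_a<1+1/\tau$ and $1\le d_a\le k$.
Each new site has a non-negative price below $e^{1/8}(1+1/\tau)-1<1$.
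It has share $1/d_a$, backlog $0$, and mass at least $1/w$.
No other value changes. \qed

\section{Deferred Proof from Section~\ref{sec:hardness}}
\label{app:hardness}

\subsection{Proof of Lemma~\ref{lem:gw}}

Given $Z_i$, the variable $Z_{i+1}$ has mean $Z_i$ and variance $Z_i$.
This gives the first part.

For the second, let $p_r$ be the probability that $G$ has height at least $r$.
Let $F_r=\E[|G|\cdot\mathbf 1\{G\text{ has height less than }r\}]$.
Then $p_0=1$ and $F_0=0$.
Conditioning on the number of children of the first vertex gives
\[
p_{r+1}=p_r\Big(1-\frac{p_r}2\Big)~,\qquad F_{r+1}=1-p_{r+1}+(1-p_r)F_r~.
\]
The first recurrence implies $1/p_{r+1}\ge1/p_r+1/2$, so $p_r\le2/(r+2)$.
Also $p_rF_r\le2/3$ for all $r$, by induction:
\[
p_{r+1}F_{r+1}\ \le\ \Big(1-\frac{p_r}2\Big)\Big(p_r+\frac23(1-p_r)\Big)\ =\ \frac23\Big(1-\frac{p_r^2}4\Big)~.
\]
The expectation in the lemma equals $F_{r+1}-F_r=1-p_{r+1}-p_rF_r\ge\frac13-\frac2{r+3}$.
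This is at least $1/4$ for $r\ge21$. \qed

\begin{thebibliography}{99}
\small

\bibitem{BCC25} X.~Bai, C.~Coester, and R.~Cosson. Unweighted layered graph traversal: Passing a crown via entropy maximization. In \emph{SODA}, 2025.

\bibitem{BB00} A.~Blum and C.~Burch. On-line learning and the metrical task system problem. \emph{Machine Learning}, 39, 2000.

\bibitem{BCGX11} P.~Brass, F.~Cabrera-Mora, A.~Gasparri, and J.~Xiao. Multirobot tree and graph exploration. \emph{IEEE Transactions on Robotics}, 27, 2011.

\bibitem{BCR22} S.~Bubeck, C.~Coester, and Y.~Rabani. Shortest paths without a map, but with an entropic regularizer. In \emph{FOCS}, 2022.

\bibitem{BCR23} S.~Bubeck, C.~Coester, and Y.~Rabani. The randomized $k$-server conjecture is false! In \emph{STOC}, 2023.

\bibitem{BCN14} N.~Buchbinder, S.~Chen, and J.~Naor. Competitive analysis via regularization. In \emph{SODA}, 2014.

\bibitem{Cos24} R.~Cosson. Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining. In \emph{SODA}, 2024.

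\bibitem{CHMV26} R.~Cosson, Y.~Huang, M.~Mitzenmacher, and A.~Vakilian. Collective tree exploration with predictions. arXiv:2611.17482, 2026.

\bibitem{CM24} R.~Cosson and L.~Massouli\'e. Collective tree exploration via potential function method. In \emph{ITCS}, 2024.

\bibitem{CM25} R.~Cosson and L.~Massouli\'e. Asynchronous collective tree exploration: Communication meets randomness. arXiv:2507.15658, 2025.

\bibitem{CM26} R.~Cosson and L.~Massouli\'e. Polylogarithmic collective tree exploration. arXiv:2609.26789, 2026.

\bibitem{CMV23} R.~Cosson, L.~Massouli\'e, and L.~Viennot. Breadth-first depth-next: Optimal collaborative exploration of trees with low diameter. arXiv:2301.13307, 2023.

\bibitem{DAm26} I.~D'Ambrosio. A deterministic constant-competitive algorithm for dynamic Mixture-of-Experts serving. arXiv:2608.16947, 2026.

\bibitem{DDKPU15} D.~Dereniowski, Y.~Disser, A.~Kosowski, D.~Paj\k{a}k, and P.~Uzna\'nski. Fast collaborative graph exploration. \emph{Information and Computation}, 243, 2015.

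\bibitem{DMNSS20} Y.~Disser, F.~Mousset, A.~Noever, N.~\v{S}kori\'c, and A.~Steger. A general lower bound for collaborative tree exploration. \emph{Theoretical Computer Science}, 811, 2020.

\bibitem{Dru13} A.~Drucker. High-confidence predictions under adversarial uncertainty. \emph{ACM Transactions on Computation Theory}, 5, 2013.

\bibitem{DLS07} M.~Dynia, J.~{\L}opusza\'nski, and C.~Schindelhauer. Why robots need maps. In \emph{SIROCCO}, 2007.

\bibitem{FGKP06} P.~Fraigniaud, L.~G\k{a}sieniec, D.~Kowalski, and A.~Pelc. Collective tree exploration. \emph{Networks}, 48, 2006. Preliminary version in \emph{LATIN}, 2004.

\bibitem{HS12} M.~Hochman and P.~Shmerkin. Local entropy averages and projections of fractal measures. \emph{Annals of Mathematics}, 175, 2012.

\bibitem{HLX26} Z.~Huang, Q.~Lou, and T.~Xiao. Mixture-of-Experts serving. arXiv:2607.17880, 2026.

\bibitem{JS04} K.~Jane\v{c}ek and S.~Shreve. Asymptotic analysis for optimal investment and consumption with transaction costs. \emph{Finance and Stochastics}, 8, 2004.

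\bibitem{OS12} C.~Ortolf and C.~Schindelhauer. Online multi-robot exploration of grid graphs with rectangular obstacles. In \emph{SPAA}, 2012.

\bibitem{OS14} C.~Ortolf and C.~Schindelhauer. A recursive approach to multi-robot exploration of trees. In \emph{SIROCCO}, 2014.

\end{thebibliography}

\end{document}
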